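\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{algo}[thm]{Algorithm}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\V}{\mathbb V}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pol}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathfrak B}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\eps}{\varepsilon}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\mean}[1]{\{\!\!\{#1\}\!\!\}}
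\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent\fbox{\scriptsize #1}\ }
\newcommand{\CIPG}{$\mathsf{C^0IPG}$}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divo}{div}

\begin{document}

\title[Instance optimality of an adaptive \CIPG{} method]{Instance optimality of an adaptive $C^0$-interior penalty Galerkin method for the biharmonic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Adaptive finite elements, $C^0$-interior penalty method, instance optimality, D\"orfler marking, biharmonic problem}
\subjclass[2020]{65N30, 65N12, 65N50, 65N15}

\begin{abstract}
We prove that the standard adaptive \CIPG{} method for the biharmonic problem is instance optimal: up to constants, no mesh with a comparable number of elements admits a smaller total error. In particular, the method converges with optimal rates. This holds in every dimension, for every polynomial degree $r\ge2$, for every penalty parameter for which the method is stable, and for every D\"orfler parameter $\theta\in(0,1)$. Previously, convergence without rates was known. The proof rests on one estimate, which says that the error indicators depend essentially only on those multilevel coefficients of the exact solution that are nearby in position and in scale. The same estimate yields linear convergence, and a short proof of plain convergence for general marking strategies.
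\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the optimality of the adaptive $C^0$-interior penalty Galerkin (\CIPG) method for the clamped plate problem
\begin{equation}\label{eq:strong}
\Delta^2u=f\quad\text{in }\Omega,\qquad u=\partial_nu=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^d$, $d\ge2$, is a bounded polyhedral Lipschitz domain and $f\in L^2(\Omega)$. The \CIPG{} method \cite{EGH,BS} avoids $C^1$-elements by combining Lagrange elements of degree $r\ge2$ with a penalty on the jumps of the normal derivative. Residual error estimators \cite{BGS,Bre} are used to steer the loop
\begin{equation}\label{eq:loop}
\mathsf{SOLVE}\to\mathsf{ESTIMATE}\to\mathsf{MARK}\to\mathsf{REFINE}.
\end{equation}

Dominicus, Gaspoz and Kreuzer \cite{DGK} proved convergence of \eqref{eq:loop} for $d=r=2$, for a large class of marking strategies and for all penalty parameters that ensure coercivity. Their proof extends the limit space technique of \cite{MSV,KG}. Kawecki and Smears \cite{KS} obtained results of the same type in two and three dimensions and for arbitrary degree, in the context of Hamilton--Jacobi--Bellman and Isaacs equations. These arguments give no rates. A contraction property is stated in \cite{FHP}, but its proof has been questioned in \cite{DGK}. Optimality of the adaptive \CIPG{} method is listed as an open problem in \cite{BGSZ}, and to our knowledge it has remained open for every choice of the parameters.

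The reason is that the usual route to optimal rates \cite{Ste07,CKNS,CFPP} is blocked. The penalty of a fixed discrete function \emph{grows} under refinement, which spoils the reduction of the estimator. For second order problems, Bonito and Nochetto \cite{BN} overcome this for sufficiently large penalty parameters by comparing with a conforming subspace, but low order Lagrange spaces need not contain a useful $C^1$-subspace. The quasi-orthogonality of Feischl \cite{Fei} concerns a bilinear form that does not depend on the mesh. Optimal rates are known for plate discretisations without such a penalty, e.g.\ \cite{HHX,SH}.

The classical theory has two further limitations, which are present already for conforming methods. First, it requires a small parameter $\theta$ in D\"orfler's marking \cite{Doe}, and this restriction cannot be removed within the axioms of \cite{CFPP}; see \cite{DK}. Very recently, Diening and Storn \cite{DS} proved optimal rates for all $\theta\in(0,1)$ for conforming Lagrange elements and the Poisson problem, and Li \cite{Li} proved optimal rates for maximum marking for the Poisson problem. Second, it is a theory of algebraic rates. The stronger property of \emph{instance optimality} is known for a modified maximum strategy and second order problems in two dimensions \cite{DKS,KSch}. We are not aware of such a result for D\"orfler marking, even with conforming elements.

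We show that the unmodified loop \eqref{eq:loop} for the \CIPG{} method with D\"orfler marking is instance optimal for all $d\ge2$, $r\ge2$ and $\theta\in(0,1)$. The only condition on the penalty parameter is uniform inf-sup stability, which is weaker than coercivity. We also prove linear convergence, and we extend the main theorem of \cite{DGK} to all $d$ and $r$. For the maximum strategy we obtain convergence, but no rates.

We never compare two discrete solutions, and we never evaluate a discrete function on a finer mesh. Hence the growth of the penalty plays no role. Instead, we attach a coefficient of the exact solution to each simplex that bisection can produce, and we bound the estimator on a set $\M$ by the coefficients near $\M$ plus a small multiple of the total error. The proof of this bound borrows from atomic decompositions and almost diagonal operators \cite{FJ,CDD}, from the cut-off arguments of numerical homogenisation \cite{MP}, and from Gudi's medius analysis \cite{Gudi}.

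Section~\ref{sec:method} describes the method and states the main result, Theorem~\ref{thm:main}. In Section~\ref{sec:main} we derive it from two auxiliary results, Proposition~\ref{prop:equiv} and Theorem~\ref{thm:loc}. These are proved in Section~\ref{sec:proofs}.

\section{The adaptive \CIPG{} finite element method and the main result}\label{sec:method}

We write $(\cdot,\cdot)_\omega$ and $\|\cdot\|_\omega$ for the inner product and norm of $L^2(\omega)$ and omit the index if $\omega=\Omega$. Derivatives of piecewise smooth functions are always taken elementwise. The weak solution $u\in H^2_0(\Omega)$ of \eqref{eq:strong} satisfies
\[
(D^2u,D^2y)=(f,y)\qquad\text{for all }y\in H^2_0(\Omega).
\]
Throughout, if numbers $c(K)\ge0$ or $c(v,K)\ge0$ are attached to indices $K$, then $c(\M)$ and $c(v,\M)$ denote their $\ell^2$-norms over $K\in\M$.

\subsection{The \CIPG{} finite element method}
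Let $\T_0$ be a conforming simplicial mesh of $\overline\Omega$. We refine by the bisection rule of Maubach and Traxler (newest vertex bisection if $d=2$), initialised as in \cite{DGS} or as in \cite{Ste08}. The former is possible for every $\T_0$. Let $\K$ be the binary forest of all closed simplices obtained from $\T_0$ by repeated bisection. Each $K\in\K$ has two children of equal volume. We denote by $\mathbb B$ the set of all partitions obtained from $\T_0$ by finitely many bisections, and by $\mathbb G\subset\mathbb B$ the conforming ones. We use two known facts; see \cite{BDD,Ste08,DGS}.
\begin{itemize}
\item[(R1)] The simplices in $\K$ fall into finitely many similarity classes.
\item[(R2)] If, for every $k$, $\T_{k+1}$ is the coarsest conforming refinement of $\T_k$ in which all elements of $\M_k\subset\T_k$ are bisected, then
\begin{equation}\label{eq:closure}
\#\T_\ell-\#\T_0\le C_{\rm cl}\sum_{k<\ell}\#\M_k\qquad\text{for all }\ell,
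\end{equation}
where $C_{\rm cl}$ depends only on the initialised mesh $\T_0$.
\end{itemize}

For $\T\in\mathbb G$, let $\F$ be the set of $(d-1)$-dimensional faces and $\mathring\F$ the set of interior ones. We set $h_K=|K|^{1/d}$ and $h_F=|F|^{1/(d-1)}$. For $K\in\T$, let $N(K)$ be the set of elements of $\T$ that intersect $K$, and let $N^j(K)$ be the $j$-fold iterated neighbourhood. Since $\Omega$ is Lipschitz, the elements containing a given point are connected through faces containing that point. By (R1), neighbours therefore have comparable size, their number is bounded, and, up to similarity, only finitely many vertex patches occur in $\mathbb G$.

Each face $F$ carries a fixed unit normal $n$, pointing outwards on $\partial\Omega$, and $\partial_n=n\cdot\nabla$. The jump $\jump\cdot$ is the trace from the element out of which $n$ points minus the trace from the other element, and $\mean\cdot$ is the average. On boundary faces both denote the trace. For $r\ge2$ and $\sigma>0$ we set
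\[
\V(\T)=\{v\in H^1_0(\Omega)\colon v|_K\in\pol_r\text{ for all }K\in\T\},\qquad
\fj(v,w)=\sum_{F\in\F}\frac\sigma{h_F}(\jump{\partial_nv},\jump{\partial_nw})_F ,
\]
and, for $v,w\in\V(\T)$,
\[
\B_\T(v,w)=(D^2v,D^2w)-\sum_{F\in\F}\Big((\mean{\partial_n^2v},\jump{\partial_nw})_F+(\mean{\partial_n^2w},\jump{\partial_nv})_F\Big)+\fj(v,w).
\]
The energy norm on $\V(\T)+H^2_0(\Omega)$ is given by $\en v_\T^2=\|D^2v\|^2+\fj(v,v)$.

Fix $\alpha>0$. We call $\T\in\mathbb G$ \emph{stable} if
\begin{equation}\label{eq:infsup}
\sup_{0\ne w\in\V(\T)}\frac{\B_\T(v,w)}{\en w_\T}\ge\alpha\,\en v_\T\qquad\text{for all }v\in\V(\T).
\end{equation}
If $\B_\T$ is coercive uniformly in $\T$, as is assumed in \cite{DGK} and holds for all $\sigma$ above a threshold $\sigma_\star$, then all meshes are stable with $\alpha$ equal to the coercivity constant. On a stable mesh there is a unique $u_\T\in\V(\T)$ with
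\begin{equation}\label{eq:discrete}
\B_\T(u_\T,w)=(f,w)\qquad\text{for all }w\in\V(\T).
\end{equation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\Omega$, $\T_0$, $r$, $\sigma$ and $\alpha$, and $a\eqsim b$ if $a\lesssim b\lesssim a$. Inverse estimates give $|\B_\T(v,w)|\lesssim\en v_\T\en w_\T$ on $\V(\T)$.

\subsection{A posteriori error bounds}
We use the standard residual indicators \cite{BGS,Bre}. For $v\in\V(\T)$ and $K\in\T$ they read
\begin{align*}
\eta(v,K)^2&=h_K^4\|f-\Delta^2v\|_K^2+\sum_{F\in\F,\,F\subset K}\frac{\sigma^2}{h_F}\|\jump{\partial_nv}\|_F^2\\
&\quad+\sum_{F\in\mathring\F,\,F\subset K}\Big(h_F\|\jump{\partial_n^2v}\|_F^2+h_F^3\|\jump{\partial_n\Delta v}\|_F^2\Big),
\end{align*}
and we abbreviate $\eta_\T(K)=\eta(u_\T,K)$. For $d=r=2$ this is the estimator used in \cite{DGK}.

For $K\in\K$, let $f_K$ be the $L^2(K)$-projection of $f$ onto $\pol_{\max\{r-4,0\}}$, and set
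\[
\osc(K)=h_K^2\|f-f_K\|_K,\qquad
\err(K)^2=\min_{q\in\pol_r}\|D^2(u-q)\|_K^2+\osc(K)^2 .
\]
Thus $\err(\cP)$ is the smallest total error that can be reached on $\cP\in\mathbb B$ with piecewise polynomials of degree $r$, without any continuity or boundary conditions.

\begin{prop}\label{prop:equiv}
For every stable $\T\in\mathbb G$, we have
\[
\eta_\T(\T)\eqsim\en{u-u_\T}_\T+\osc(\T)\eqsim\err(\T).
\]
\end{prop}

For $d=r=2$ this is known from \cite{BGS,Gudi,CGN}. A proof of the general case is included in Section~\ref{sec:equiv}.

\subsection{The adaptive \CIPG{} method}
We replace the index $\T_k$ by $k$ and write $\err_k=\err(\T_k)$.

\begin{algo}\label{algo}
For $k=0,1,2,\dots$ perform the following steps.
\begin{enumerate}
\item $\mathsf{SOLVE}$: compute the solution $u_k\in\V(\T_k)$ of \eqref{eq:discrete}.
\item $\mathsf{ESTIMATE}$: compute $\eta_k(K)$ for all $K\in\T_k$.
\item $\mathsf{MARK}$: select $\M_k\subset\T_k$.
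\item $\mathsf{REFINE}$: choose a refinement $\T_{k+1}\in\mathbb G$ of $\T_k$ with $\M_k\cap\T_{k+1}=\emptyset$.
\end{enumerate}
\end{algo}

We consider three conditions on $\mathsf{MARK}$. The first is the one of \cite{MSV,DGK}: for a fixed function $g\colon[0,\infty)\to[0,\infty)$ that is continuous at $0$ with $g(0)=0$,
\begin{equation}\label{eq:general}
\eta_k(K)\le g(\eta_k(\M_k))\qquad\text{for all }K\in\T_k\setminus\M_k .
\end{equation}
The second is D\"orfler's criterion with parameter $\theta\in(0,1]$,
\begin{equation}\label{eq:doerfler}
\eta_k(\M_k)^2\ge\theta\,\eta_k(\T_k)^2 .
\end{equation}
The third asks for minimal cardinality up to a fixed factor $C_{\min}\ge1$,
\begin{equation}\label{eq:minimal}
\#\M_k\le C_{\min}\,\#\M\qquad\text{for all }\M\subset\T_k\text{ with }\eta_k(\M)^2\ge\theta\,\eta_k(\T_k)^2 .
\end{equation}

\subsection{The main result}

\begin{thm}\label{thm:main}
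Let $d\ge2$ and $r\ge2$, and suppose that the meshes produced by Algorithm~\ref{algo} are stable.
\begin{itemize}
\item[(a)] \emph{Convergence.} If \eqref{eq:general} holds, then $\eta_k(\T_k)\to0$ and $\en{u-u_k}_k\to0$ as $k\to\infty$.
\item[(b)] \emph{Linear convergence.} If \eqref{eq:doerfler} holds with $\theta\in(0,1]$, then there are $C>0$ and $q\in(0,1)$ with
\[
\eta_{k+n}(\T_{k+n})\le Cq^n\,\eta_k(\T_k)\qquad\text{for all }k,n\in\N_0 .
\]
\item[(c)] \emph{Instance optimality.} If \eqref{eq:doerfler} and \eqref{eq:minimal} hold with $\theta\in(0,1)$, and $\mathsf{REFINE}$ is as in \textup{(R2)}, then there are $C,c>0$ such that, for all $k\in\N_0$,
\[
\en{u-u_k}_k+\osc(\T_k)\le C\min\big\{\err(\cP)\colon\cP\in\mathbb B,\ \#\cP-\#\T_0\le c\,(\#\T_k-\#\T_0)\big\}.
\]
\end{itemize}
The constants depend only on $\Omega$, $\T_0$, $r$, $\sigma$, $\alpha$, $\theta$ and, in \textup{(c)}, on $C_{\min}$. In particular, they do not depend on $f$.
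\end{thm}

\begin{cor}[Optimal rates]\label{cor:rates}
In the situation of Theorem~\ref{thm:main}\textup{(c)}, let $s,M>0$, and suppose that for each $n\in\N_0$ there is $\cP\in\mathbb B$ with $\#\cP-\#\T_0\le n$ and $\err(\cP)\le M(n+1)^{-s}$. Then
\[
\en{u-u_k}_k+\eta_k(\T_k)\le C_sM\Big(\sum_{j=0}^k\#\T_j\Big)^{-s}\qquad\text{for all }k\in\N_0,
\]
where $C_s$ depends only on $s$ and on the quantities listed in Theorem~\ref{thm:main}.
\end{cor}

\begin{rem}
The value $\theta=1$ has to be excluded in (c): if $r=2$ and $f\ne0$ almost everywhere, it forces all elements to be marked. Likewise, \eqref{eq:general} admits uniform refinement and therefore cannot imply optimality. We do not track how the constants depend on $r$, $\sigma$ and $\theta$.
\end{rem}

\section{Proof of the main result Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Coefficients on the forest}
For $K\in\K$ and $z\in H^2(K)$, define $\Pi_Kz\in\pol_r$ by
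\[
(D^2(z-\Pi_Kz),D^2q)_K=0\quad\text{for all }q\in\pol_r,\qquad\int_K(z-\Pi_Kz)=0,\qquad\int_K\nabla(z-\Pi_Kz)=0 .
\]
Let $\Pi_\cP$ be the corresponding elementwise operator on a partition $\cP$. If $K_1,K_2$ are the children of $K$, we set
\[
W_Kz=D^2(\Pi_{K_i}z-\Pi_Kz)\quad\text{on }K_i,\ i=1,2,\qquad W_Kz=0\quad\text{outside }K .
\]
Then $W_Kz$ is orthogonal to $D^2\pol_r$ on $K$. In particular, $(W_Ky,W_{K'}z)=0$ for $K\ne K'$. We define the \emph{coefficient} $e(K)\ge0$ by
\begin{equation}\label{eq:e}
e(K)^2=\err(K)^2-\err(K_1)^2-\err(K_2)^2\ \ge\ \|W_Ku\|^2+(1-2^{-4/d})\osc(K)^2 .
\end{equation}
The inequality follows from Pythagoras' theorem and $h_{K_i}=2^{-1/d}h_K$.

For $\cP\in\mathbb B$, let $\D(\cP)\subset\K$ consist of the elements of $\cP$ and all their descendants. Its complement consists of the elements that were bisected to create $\cP$. Since $D^2\pol_r$ contains the constant symmetric matrices, $\err$ tends to zero under uniform refinement. Telescoping \eqref{eq:e} therefore gives
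\begin{equation}\label{eq:tail}
\err(\cP)=e(\D(\cP)),\qquad\#(\K\setminus\D(\cP))=\#\cP-\#\T_0 .
\end{equation}
In particular, $\err_k$ is non-increasing and $e(\K)=\err_0<\infty$.

\subsection{Localisation of the estimator}
We measure distance in position and scale simultaneously. On $\R^d\times(0,\infty)$, consider the following variant of the hyperbolic metric, cf.\ \cite{Ibr}:
\[
\dist\big((x_1,t_1),(x_2,t_2)\big)=\log_2\frac{m_{12}^2}{t_1t_2},\qquad m_{ij}=|x_i-x_j|+\max\{t_i,t_j\}.
\]
The triangle inequality amounts to $t_2m_{13}\le m_{12}m_{23}$, which follows by expanding the product. Clearly,
\begin{equation}\label{eq:dist}
|x_1-x_2|\le\Lambda\max\{t_1,t_2\}\quad\Longrightarrow\quad
\dist\big((x_1,t_1),(x_2,t_2)\big)\le\Big|\log_2\frac{t_1}{t_2}\Big|+2\log_2(1+\Lambda).
\end{equation}
We identify $K\in\K$ with $(x_K,h_K)$, where $x_K$ is the barycentre, and for finite $\M\subset\K$ we set
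\[
U_L(\M)=\{K'\in\K\colon\dist(K,K')\le L\text{ for some }K\in\M\}.
\]
If $\dist(K,K')\le L$, then $2^{-L}\le h_{K'}/h_K\le2^L$ and $|x_K-x_{K'}|\le2^Lh_K$. Almost every point lies in at most $2dL+1$ simplices of such sizes. Comparing volumes, we find a constant $n_L$, depending only on $L$ and $\T_0$, with
\begin{equation}\label{eq:count}
\#U_L(K)\le n_L\qquad\text{for all }K\in\K .
\end{equation}
By \eqref{eq:dist}, we can fix $L_0\eqsim1$ such that $U_{L_0}(K)$ contains the children of $K$, as well as $N^3(K)$ for every $\T\in\mathbb G$ with $K\in\T$.

The following theorem is the core of the paper. Its proof is given in Section~\ref{sec:loc}.

\begin{thm}[Localisation]\label{thm:loc}
For every $\eps>0$ there exist $L,C_\eps>0$, depending only on $\eps$, $\Omega$, $\T_0$, $r$, $\sigma$ and $\alpha$, such that for all stable $\T\in\mathbb G$ and all $\M\subset\T$,
\begin{equation}\label{eq:loc}
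\eta_\T(\M)\le\eps\err(\T)+C_\eps\,e\big(\D(\T)\cap U_L(\M)\big).
\end{equation}
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:equiv}, there is $c_0\eqsim1$ with $c_0\err_k\le\eta_k(\T_k)\lesssim\err_k$. Marked elements are bisected, so the sets $\M_k$ are pairwise disjoint. By \eqref{eq:count}, each $K\in\K$ thus lies in $U_L(\M_k)$ for at most $n_L$ indices $k$. With \eqref{eq:tail} we get
\begin{equation}\label{eq:sum}
\sum_{k\ge\ell}e\big(\D(\T_k)\cap U_L(\M_k)\big)^2\le n_L\err_\ell^2\qquad\text{for all }\ell\in\N_0 .
\end{equation}

\begin{proof}[Proof of \textup{(a)}]
From \eqref{eq:loc} and \eqref{eq:sum} we have $\limsup_k\eta_k(\M_k)\le\eps\err_0$ for every $\eps>0$. Hence $\eta_k(\M_k)\to0$, and \eqref{eq:general} implies $\max_{K\in\T_k}\eta_k(K)\to0$.

Given $\eps>0$, take $L$ and $C_\eps$ from Theorem~\ref{thm:loc}, and choose a finite set $\A\subset\K$ with $C_\eps e(\K\setminus\A)\le\eps$. For $\M=\T_k\setminus U_L(\A)$ we have $U_L(\M)\cap\A=\emptyset$. Therefore
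\[
\eta_k(\T_k)\le\eps\err_0+\eps+(n_L\#\A)^{1/2}\max_{K\in\T_k}\eta_k(K).
\]
Letting $k\to\infty$ and then $\eps\to0$ gives $\eta_k(\T_k)\to0$. Proposition~\ref{prop:equiv} yields the convergence of the error.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
We apply \eqref{eq:loc} to $\M_k$ with $\eps=c_0\sqrt\theta/2$. Since $\eta_k(\M_k)\ge2\eps\err_k$ by \eqref{eq:doerfler}, we obtain
\[
\eps\err_k\le C_\eps\,e\big(\D(\T_k)\cap U_L(\M_k)\big).
\]
Hence \eqref{eq:sum} shows $s_\ell:=\sum_{k\ge\ell}\err_k^2\le C_1\err_\ell^2$ with $C_1=1+n_LC_\eps^2/\eps^2$. It follows that $s_{\ell+1}=s_\ell-\err_\ell^2\le(1-C_1^{-1})s_\ell$, and thus
\begin{equation}\label{eq:linear}
\err_{k+n}^2\le s_{k+n}\le C_1(1-C_1^{-1})^n\err_k^2 .
\end{equation}
By Proposition~\ref{prop:equiv}, this is the assertion.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Let $\eps=c_0\sqrt{1-\theta}/2$, take $L$ and $C_\eps$ from Theorem~\ref{thm:loc}, and set $\delta=\min\{1,\eps/(\sqrt2\,C_\eps)\}$. By \eqref{eq:linear}, there is $n\in\N$ with $\err_{k+n}\le\delta\err_k$ for all $k$. For $\cP\in\mathbb B$ we define
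\[
\A_k=\D(\T_k)\setminus\big(\D(\T_{k+n})\cup\D(\cP)\big).
\]
These are the elements that the algorithm bisects between the steps $k$ and $k+n$ and that are also bisected in $\cP$. Since the sets $\D(\T_k)$ decrease, every element belongs to at most $n$ of the sets $\A_k$. So \eqref{eq:tail} gives
\begin{equation}\label{eq:charge}
\sum_{k\ge0}\#\A_k\le n\,(\#\cP-\#\T_0).
\end{equation}

\step1 We claim that
\begin{equation}\label{eq:marked}
\err(\cP)\le\delta\err_k\quad\Longrightarrow\quad\#\M_k\le C_{\min}n_L\,\#\A_k .
\end{equation}
Indeed, let $\M=\T_k\setminus U_L(\A_k)$. Then $U_L(\M)\cap\A_k=\emptyset$, and hence
\[
e\big(\D(\T_k)\cap U_L(\M)\big)^2\le\err_{k+n}^2+\err(\cP)^2\le2\delta^2\err_k^2 .
\]
Now \eqref{eq:loc} yields $\eta_k(\M)\le2\eps\err_k\le\sqrt{1-\theta}\,\eta_k(\T_k)$. The complement $\T_k\cap U_L(\A_k)$ therefore satisfies D\"orfler's criterion, and \eqref{eq:marked} follows from \eqref{eq:minimal} and \eqref{eq:count}.

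\step2 Set $c=(2C_{\rm cl}C_{\min}n_Ln)^{-1}$ and suppose that $\#\cP-\#\T_0\le c\,(\#\T_\ell-\#\T_0)$. If $\err(\cP)\le\delta\err_\ell$, then by monotonicity \eqref{eq:marked} applies to all $k\le\ell$. Together with \eqref{eq:closure} and \eqref{eq:charge}, this gives
\[
\#\T_\ell-\#\T_0\le C_{\rm cl}C_{\min}n_Ln\,(\#\cP-\#\T_0)\le\tfrac12(\#\T_\ell-\#\T_0),
\]
so that $\T_\ell=\T_0=\cP$. Thus $\err_\ell\le\delta^{-1}\err(\cP)$ in any case, and Proposition~\ref{prop:equiv} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
Let $C$ denote generic constants of the same kind as $C_s$. Part (c) with $n=\lfloor c(\#\T_j-\#\T_0)\rfloor$ gives $\err_j\le CM(\#\T_j)^{-s}$. We may assume $\err_k>0$. Then, by (b), we have for $j\le k$ that
\[
\#\T_j\le C(M/\err_j)^{1/s}\le Cq^{(k-j)/s}(M/\err_k)^{1/s}.
\]
It remains to sum over $j$ and to use Proposition~\ref{prop:equiv}.
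\end{proof}

\section{Proofs of Proposition~\ref{prop:equiv} and Theorem~\ref{thm:loc}}\label{sec:proofs}

From now on $\T\in\mathbb G$ is fixed, and we drop the index $\T$ from $\B$ and $\en\cdot$. We first collect local estimates and construct operators between $\V(\T)$ and $H^2_0(\Omega)$. These suffice for Proposition~\ref{prop:equiv}. We then show that $\B$ is almost diagonal with respect to a multilevel decomposition of $H^2_0(\Omega)$, and deduce Theorem~\ref{thm:loc}.

\subsection{Preliminary results}
For $K\in\K$ and $z\in H^2(K)$, we introduce a norm that scales like $\|D^2z\|_K$ but is weaker, and the corresponding best approximation error:
\[
\gamma(z,K)^2=h_K^{-4}\|z\|_K^2+h_K^{-2}\|\nabla z\|_K^2+h_K^{-1}\|\nabla z\|_{\partial K}^2,\qquad
\bar\gamma(z,K)=\min_{q\in\pol_r}\gamma(z-q,K).
\]
The trace inequality $\|\varphi\|_{\partial K}^2\lesssim h_K^{-1}\|\varphi\|_K^2+\|\varphi\|_K\|\nabla\varphi\|_K$ gives $h_K^{-3/2}\|z\|_{\partial K}\lesssim\gamma(z,K)$ and
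\begin{equation}\label{eq:gamma}
\gamma(z,K)^2\lesssim h_K^{-4}\|z\|_K^2+h_K^{-2}\|\nabla z\|_K^2+h_K^{-1}\|\nabla z\|_K\|D^2z\|_K .
\end{equation}
For polynomials $q$ of bounded degree we have $\gamma(q,K)\eqsim h_K^{-2}\|q\|_K$. One integration by parts shows
\begin{equation}\label{eq:weak}
|(D^2z,\tau)_K|\lesssim\gamma(z,K)\big(\|\tau\|_K+h_K\|\nabla\tau\|_K\big)\qquad\text{for all }\tau\in H^1(K)^{d\times d}.
\end{equation}
Choosing $\tau=D^2\Pi_Kz$ and using an inverse estimate, we obtain
\begin{equation}\label{eq:Pi}
\|D^2\Pi_Kz\|_K\lesssim\gamma(z,K).
\end{equation}

\begin{lem}\label{lem:ehrling}
For $K\in\K$ and $z\in H^2(K)$, we have $\bar\gamma(z,K)\lesssim\|D^2(z-\Pi_Kz)\|_K$. Moreover, for every $\eps>0$ there are $m\in\N$ and $C_\eps'$, independent of $K$ and $z$, such that
\[
\bar\gamma(z,K)\le\eps\|D^2(z-\Pi_Kz)\|_K+C_\eps'\Big(\sum_{K'}\|W_{K'}z\|^2\Big)^{1/2},
\]
where $K'$ runs through $K$ and its descendants of relative generation less than $m$.
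\end{lem}

\begin{proof}
Let $\zeta=z-\Pi_Kz$. Poincar\'e's inequality gives $\|\zeta\|_K\lesssim h_K\|\nabla\zeta\|_K\lesssim h_K^2\|D^2\zeta\|_K$. Hence \eqref{eq:gamma} implies
\begin{equation}\label{eq:interp}
\bar\gamma(z,K)^2\lesssim h_K^{-1}\|\nabla\zeta\|_K\|D^2\zeta\|_K,
\end{equation}
and the first claim follows.

Since $\nabla\zeta$ has mean zero, Bogovski\u\i's theorem \cite[Section III.3]{Gal} provides $\tau\in H^1_0(K)^{d\times d}$ with $\divo\tau=\nabla\zeta$ and $\|\nabla\tau\|_K\lesssim\|\nabla\zeta\|_K$. The constant is uniform by (R1). Let $\tau_m$ be the elementwise mean of $\tau$ on the descendants of $K$ of relative generation $m$. Then
\[
\|\tau_m\|_K\lesssim h_K\|\nabla\zeta\|_K,\qquad\|\tau-\tau_m\|_K\lesssim2^{-m/d}h_K\|\nabla\zeta\|_K .
\]
The symmetric part of $\tau_m$ is the Hessian of a piecewise quadratic function, so $(D^2\zeta,\tau_m)_K=(\sum_{K'}W_{K'}z,\tau_m)_K$. From $\|\nabla\zeta\|_K^2=-(D^2\zeta,\tau)_K$ we thus infer
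\[
h_K^{-1}\|\nabla\zeta\|_K\lesssim\Big(\sum_{K'}\|W_{K'}z\|^2\Big)^{1/2}+2^{-m/d}\|D^2\zeta\|_K .
\]
We insert this in \eqref{eq:interp}, choose $m$ large and apply Young's inequality.
\end{proof}

Let $\xi(v,K)$ denote the indicator $\eta(v,K)$ with $f$ replaced by $0$. This is a seminorm in $v$. By the triangle inequality and inverse estimates,
\begin{equation}\label{eq:xi}
\eta(v+w,K)\le\eta(v,K)+\xi(w,K),\qquad\xi(w,\T)\lesssim\en w .
\end{equation}
For $v\in\V(\T)$ and $z\in\V(\T)+H^2_0(\Omega)$, we set
\[
\fb(v,z)=(D^2v,D^2z)-\sum_{F\in\F}(\mean{\partial_n^2v},\jump{\partial_nz})_F,\qquad R(v,z)=(f,z)-\fb(v,z).
\]
Let $\nabla_t$ be the tangential gradient on a face. Since $z\in H^1_0(\Omega)$, elementwise integration by parts gives
\begin{equation}\label{eq:ibp}
\fb(v,z)=(\Delta^2v,z)+\sum_{F\in\mathring\F}\Big((\jump{\partial_n^2v},\mean{\partial_nz})_F+(\nabla_t\jump{\partial_nv},\nabla_tz)_F-(\jump{\partial_n\Delta v},z)_F\Big).
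\end{equation}
With an inverse estimate for $\nabla_t\jump{\partial_nv}$, this implies
\begin{equation}\label{eq:res}
|\fb(v,z)|\lesssim\sum_{K\in\T}\xi(v,K)\gamma(z,K),\qquad|R(v,z)|\lesssim\sum_{K\in\T}\eta(v,K)\gamma(z,K).
\end{equation}
Note that $\B(v,w)=\fb(v,w)+\fb(w,v)-(D^2v,D^2w)+\fj(v,w)$, and that $\fb(v,z)=(D^2v,D^2z)$ if $z\in H^2_0(\Omega)$. Consequently, for all $v,w\in\V(\T)$ and $y,z\in H^2_0(\Omega)$,
\begin{equation}\label{eq:identity}
\B(v,w)=(D^2y,D^2z)-(D^2(y-v),D^2(z-w))+\fb(v,w-z)+\fb(w,v-y)+\fj(v,w).
\end{equation}

\subsection{Smoothing and quasi-interpolation}
Let $\pi$ be the elementwise $L^2$-projection onto $\pol_r$. For $y\in H^2_0(\Omega)$, we define $\I y\in\V(\T)$ by averaging the values of $\pi y$ at each interior Lagrange node and taking the value $0$ at the boundary nodes.

\begin{lem}[Quasi-interpolation]\label{lem:I}
For $y\in H^2_0(\Omega)$ and $K\in\T$, we have
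\[
\gamma(y-\I y,K)\lesssim\bar\gamma(y,N(K)),\qquad\en{\I y}\lesssim\|D^2y\| .
\]
\end{lem}

\begin{proof}
The projection $\pi$ is stable with respect to $\gamma(\cdot,K)$, whence $\gamma(y-\pi y,K)\lesssim\bar\gamma(y,K)$. As usual for nodal averaging, cf.\ \cite{KP}, the difference between $(\pi y)|_K$ and $\I y$ at a node is bounded by the jumps of $\pi y$ across the faces containing that node, boundary faces included. Since $\jump y=0$, this gives
\[
\gamma(\pi y-\I y,K)\lesssim\sum_{F\cap K\ne\emptyset}h_F^{-3/2}\|\jump{\pi y-y}\|_F\lesssim\gamma(y-\pi y,N(K)),
\]
and the first estimate follows. For the second, write $D^2\I y=D^2\Pi_\T y-D^2\Pi_\T(y-\I y)$ and $\jump{\partial_n\I y}=\jump{\partial_n(\I y-y)}$. Then \eqref{eq:Pi} and Lemma~\ref{lem:ehrling} show $\en{\I y}\lesssim\|D^2y\|+\gamma(y-\I y,\T)\lesssim\|D^2y\|$.
\end{proof}

The next operator replaces the Hsieh--Clough--Tocher smoothing of \cite{BGS,DGK}. The correction by bubble functions is a familiar device; see e.g.\ \cite{VZ}.

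\begin{lem}[Smoothing]\label{lem:E}
There is a linear operator $\E\colon\V(\T)\to H^2_0(\Omega)$ such that, for all $v\in\V(\T)$, the function $\E v$ is smooth on each $K\in\T$, $\I\E v=v$, and
\begin{equation}\label{eq:E}
\gamma(v-\E v,K)^2+\sum_{i=0}^3h_K^{2i-4}\|D^i(v-\E v)\|_K^2\lesssim\sum_{F\cap K\ne\emptyset}h_F^{-1}\|\jump{\partial_nv}\|_F^2 .
\end{equation}
In particular, $\|D^2\E v\|\lesssim\en v$.
\end{lem}

\begin{proof}
\step1 For a vertex $a$ of $\T$, let $\omega_a$ be its patch, $h_a=\diam\omega_a$, and $\lambda_a$ the piecewise affine hat function. Let $V_a$ be the space of continuous piecewise polynomials of degree $r$ on $\omega_a$ that vanish on the boundary faces containing $a$. Let $Z_a\subset V_a$ be the subspace on which $\jump{\partial_n\,\cdot\,}=0$ for all faces containing $a$, and let $s_a$ be the $L^2(\omega_a)$-projection of $v|_{\omega_a}\in V_a$ onto $Z_a$. Then
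\begin{equation}\label{eq:spline}
h_a^{-4}\|v-s_a\|_{\omega_a}^2\lesssim\sum_{F\ni a}h_F^{-1}\|\jump{\partial_nv}\|_F^2 .
\end{equation}
Indeed, both sides are squares of seminorms on the finite dimensional space $V_a$ with the same kernel $Z_a$. They scale alike, and there are only finitely many patches up to similarity.

\step2 In a Lipschitz domain, the geodesic and Euclidean distances are comparable. Hence the subsets $\{\lambda_a\ge\frac1{d+1}\}$ and $\{\lambda_a\le\frac1{2d+2}\}$ of $\overline\Omega$ have Euclidean distance $\gtrsim h_a$. Choose $\psi_a\in C^\infty(\R^d;[0,1])$ equal to $1$ on the first set and to $0$ on the second, with $|D^i\psi_a|\lesssim h_a^{-i}$ for $i\le3$. On $\overline\Omega$ we have $\sum_a\psi_a\ge1$, so the functions $\varphi_a=\psi_a/\sum_{a'}\psi_{a'}$ form a smooth partition of unity with the same bounds.

The function $\varphi_as_a$ vanishes near the faces of the patch that do not contain $a$. After extension by zero to $\R^d$, it is $C^1$ across all other faces, including those on $\partial\Omega$. Thus $\tilde v=\sum_a\varphi_as_a$ belongs to $H^2_0(\Omega)$. On $K$ we have $v-\tilde v=\sum_{a\in K}\varphi_a(v-s_a)$. Therefore, \eqref{eq:spline}, inverse estimates and \eqref{eq:gamma} give \eqref{eq:E} with $\tilde v$ in place of $\E v$.

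\step3 Let $b_K\in H^2_0(K)$ be the product of the squared barycentric coordinates of $K$. Define $q_K\in\pol_r$ by $(b_Kq_K,q)_K=(v-\tilde v,q)_K$ for all $q\in\pol_r$. Then $\|q_K\|_K\lesssim\|v-\tilde v\|_K$, so $\E v=\tilde v+\sum_Kb_Kq_K$ satisfies \eqref{eq:E}. By construction $\pi\E v=v$, and hence $\I\E v=v$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:equiv}}\label{sec:equiv}
Verf\"urth's bubble function technique \cite{Ver} yields a lower bound for the error even in the weak norm $\gamma$.

\begin{lem}\label{lem:eff}
For $v\in\V(\T)$ and $K\in\T$, we have $\eta(v,K)\lesssim\gamma(u-v,N(K))+\osc(N(K))$.
\end{lem}

\begin{proof}
The bound for the penalty term follows from $\jump{\partial_nv}=\jump{\partial_n(v-u)}$. If $z\in H^2_0(\Omega)$ is a piecewise polynomial of bounded degree, then \eqref{eq:weak} gives
\begin{equation}\label{eq:bubble}
|R(v,z)|=|(D^2(u-v),D^2z)|\lesssim\sum_{K'\in\T}\gamma(u-v,K')\,h_{K'}^{-2}\|z\|_{K'} .
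\end{equation}
We combine this with the representation \eqref{eq:ibp} for three choices of $z$. The choice $z=b_K(f_K-\Delta^2v)$ gives
\[
h_K^2\|f-\Delta^2v\|_K\lesssim\gamma(u-v,K)+\osc(K).
\]

Now let $F=K\cap K'\in\mathring\F$. Let $b_F$ be the product of the squares of the $2d$ barycentric coordinates of $K$ and $K'$ that belong to the vertices of $F$. We regard $b_F$ as a polynomial on $K\cup K'$ and extend it by zero. Then $b_Fq\in H^2_0(\Omega)$ for every polynomial $q$, and $b_F>0$ inside $F$. Polynomials on $F$ are extended constantly in the direction $n$.

Take $z=b_F\nu J$, where $J=\jump{\partial_n^2v}$ and $\nu$ is the signed distance to the hyperplane of $F$. On $F$ we have $z=0$ and $\partial_nz=b_FJ$, and $\|z\|\lesssim h_F^{3/2}\|J\|_F$. Hence \eqref{eq:ibp}, \eqref{eq:bubble} and the bounds for the element residuals on $K$ and $K'$ give the required estimate for $h_F^{1/2}\|J\|_F$.

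Finally, take $z=b_FJ'$ with $J'=\jump{\partial_n\Delta v}$, for which $\|z\|\lesssim h_F^{1/2}\|J'\|_F$. All other residuals in \eqref{eq:ibp} have already been estimated, and the bound for $h_F^{3/2}\|J'\|_F$ follows.
\end{proof}

For $K\in\T$, set $\mu(K)=\bar\gamma(u,K)+\osc(K)$. By Lemma~\ref{lem:ehrling}, we have $\mu(\T)\lesssim\err(\T)$. It will be essential that the test function enters the next estimate only through $\xi$, and not through the energy norm.

\begin{lem}\label{lem:data}
Let $\T$ be stable and $p=u_\T-\I u$. Then $\eta(\I u,K)\lesssim\mu(N^2(K))$ for all $K\in\T$, and
\begin{equation}\label{eq:data}
|\B(p,w)|\lesssim\sum_{K\in\T}\mu(N^3(K))\,\xi(w,K)\qquad\text{for all }w\in\V(\T).
\end{equation}
In particular, $\en p\lesssim\err(\T)$.
\end{lem}

\begin{proof}
Let $v=\I u$. Lemmas~\ref{lem:I} and~\ref{lem:eff} give $\eta(v,K)+\gamma(u-v,K)\lesssim\mu(N^2(K))$. We use \eqref{eq:discrete} and then \eqref{eq:identity} with $y=u$ and $z=\E w$. Since $(D^2u,D^2z)=(f,z)$, we obtain
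\[
\B(p,w)=R(v,w-z)+(D^2(u-v),D^2(z-w))-\fb(w,v-u)-\fj(v,w).
\]
We estimate the first and third terms by \eqref{eq:res} and the second by \eqref{eq:weak}. The right-hand side of \eqref{eq:E}, for the function $w$, is $\lesssim\xi(w,N(K))^2$. Altogether,
\[
|\B(p,w)|\lesssim\sum_{K\in\T}\big(\eta(v,K)+\gamma(u-v,K)\big)\,\xi(w,N(K)),
\]
which implies \eqref{eq:data}. The last claim follows from \eqref{eq:infsup} and \eqref{eq:xi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:equiv}]
By \eqref{eq:xi} and Lemma~\ref{lem:data}, we have $\eta_\T(\T)\lesssim\eta(\I u,\T)+\en p\lesssim\err(\T)$. The inequalities $\err(\T)\le\en{u-u_\T}+\osc(\T)$ and $\osc(\T)\le\eta_\T(\T)$ hold by definition. It remains to prove $\en{u-u_\T}\lesssim\eta_\T(\T)$.

Let $y=u-\E u_\T$ and $w=\I y$. By \eqref{eq:discrete},
\[
(D^2(u-u_\T),D^2y)=R(u_\T,y)=R(u_\T,y-w)-\sum_{F\in\F}(\mean{\partial_n^2w},\jump{\partial_nu_\T})_F+\fj(u_\T,w).
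\]
By \eqref{eq:res}, Lemmas~\ref{lem:ehrling} and~\ref{lem:I}, and an inverse estimate, the right-hand side is $\lesssim\eta_\T(\T)\|D^2y\|$. Moreover, \eqref{eq:E} gives $\en{u_\T-\E u_\T}\lesssim\eta_\T(\T)$. Hence $\|D^2y\|\lesssim\eta_\T(\T)$, and the triangle inequality concludes the proof.
\end{proof}

\subsection{A multilevel decomposition}
Let $t_j=2^{-j}\diam\Omega$ and $\Q=\{(x,t_j)\colon j\ge1,\ x\in t_j\mathbb Z^d\}$. The next lemma is a smooth atomic decomposition in the spirit of \cite{FJ}. We include a proof because of the boundary conditions.

\begin{lem}\label{lem:atoms}
For each $y\in H^2_0(\Omega)$ there exist functions $y_Q\in C_0^\infty(\Omega)$, $Q=(x,t)\in\Q$, supported in $x+[-t,t]^d$, with the following properties. Set
\[
c_y(Q)^2=\sum_{i=0}^3t^{2i-4}\|D^iy_Q\|^2 .
\]
For every $\A\subset\Q$, the series $y_\A=\sum_{Q\in\A}y_Q$ converges unconditionally in $H^2_0(\Omega)$, and
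\[
y=y_\Q,\qquad\|D^2y_\A\|\lesssim c_y(\A),\qquad c_y(\Q)\lesssim\|D^2y\| .
\]
\end{lem}

\begin{proof}
\step1 Extend $y$ by zero to $H^2(\R^d)$. Let $\phi$ be a smooth function with compact support in the open unit ball and $\hat\phi(\omega)=1+O(|\omega|^3)$, and set $\phi_j=t_j^{-d}\phi(\cdot/t_j)$. Let $d_\Omega$ be the Euclidean distance to $\partial\Omega$ and $S_j=\{x\in\Omega\colon d_\Omega(x)<2t_j\}$. We use Plancherel's theorem and Hardy's inequality $\|y/d_\Omega^2\|\lesssim\|D^2y\|$, see \cite[Section 1.4.4]{Gri}. Summing geometric series under the integrals, we obtain
\[
\sum_{j\ge0}\Big(t_j^{-4}\|y-\phi_j*y\|^2+t_j^2\|D^3(\phi_j*y)\|^2+t_j^{-4}\|y\|_{S_j}^2\Big)\lesssim\|D^2y\|^2 .
\]
Let $\zeta_0=0$. For $j\ge1$, choose $\zeta_j\in C_0^\infty(\Omega;[0,1])$ with $\zeta_j=1$ where $d_\Omega\ge t_j$ and $|D^i\zeta_j|\lesssim t_j^{-i}$ for $i\le3$. Set $z_j=\zeta_j(\phi_j*y)$. At points where $d_\Omega\le t_j$, the convolution only involves $y|_{S_j}$. Therefore,
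\[
\|y-z_j\|\le\|y-\phi_j*y\|+\|y\|_{S_j},\qquad\|D^3z_j\|\lesssim\|D^3(\phi_j*y)\|+t_j^{-3}\|y\|_{S_j}.
\]
The functions $y_j=z_j-z_{j-1}\in C_0^\infty(\Omega)$ thus satisfy $y=\sum_{j\ge1}y_j$ in $L^2(\Omega)$, and
\[
\sum_{j\ge1}t_j^{2i-4}\|D^iy_j\|^2\lesssim\|D^2y\|^2
\]
for $i=0$ and $i=3$. By interpolation, this holds for $i=1,2$ as well. Multiplying $y_j$ by a standard smooth partition of unity on the lattice $t_j\mathbb Z^d$ gives the functions $y_Q$ and the bound for $c_y(\Q)$.

\step2 Let $\A_j$ be the part of $\A$ at scale $t_j$. The supports at one scale have bounded overlap, so
\begin{equation}\label{eq:level}
\|D^iy_{\A_j}\|\lesssim t_j^{2-i}c_y(\A_j),\qquad i=0,\dots,3 .
\end{equation}
For $j\le l$, integration by parts gives
\[
|(D^2y_{\A_j},D^2y_{\A_l})|\lesssim\|D^3y_{\A_j}\|\,\|\nabla y_{\A_l}\|\lesssim2^{j-l}c_y(\A_j)c_y(\A_l).
\]
This proves $\|D^2y_\A\|\lesssim c_y(\A)$ for finite $\A$. Unconditional convergence and the general case follow.
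\end{proof}

For $K\in\K$, we define a continuous seminorm on $H^2_0(\Omega)$, which does not depend on $\T$, by
\[
\beta(y,K)=\min_{q\in\pol_2}\gamma(y-q,U_{L_0}(K))\quad\text{if }K\notin\T_0,\qquad
\beta(y,K)=\gamma(y,U_{L_0}(K))\quad\text{if }K\in\T_0 .
\]

\begin{lem}\label{lem:beta}
For $y,z\in H^2_0(\Omega)$, we have $\xi(\I y,K)\lesssim\beta(y,K)$ for all $K\in\T$, and
\[
|\B(\I y,\I z)|\lesssim\sum_{K\in\K}\beta(y,K)\beta(z,K).
\]
\end{lem}

\begin{proof}
\step1 Let $K\in\T$, and let $q$ realise $\beta(y,K)$, with $q=0$ if $K\in\T_0$. Since $N^2(K)\subset U_{L_0}(K)$ and $\pol_2\subset\pol_r$, Lemma~\ref{lem:I} gives
\begin{equation}\label{eq:beta1}
\gamma(y-\I y,N(K))+\gamma(\I y-q,N(K))\lesssim\beta(y,K).
\end{equation}
The first term controls the jumps $\jump{\partial_n\I y}=\jump{\partial_n(\I y-y)}$ in $\xi(\I y,K)$. The other contributions to $\xi(\I y,K)$ involve no boundary faces and do not change if $q$ is subtracted from $\I y$. By inverse estimates, they are controlled by the second term. This proves the first claim.

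\step2 We use \eqref{eq:identity} with $v=\I y$ and $w=\I z$. By \eqref{eq:res}, \eqref{eq:beta1} and the first claim, its last three terms are bounded by a multiple of $\sum_{K\in\T}\beta(y,K)\beta(z,K)$. By the definition of $\Pi_\T$, the first two terms add up to
\[
(D^2\Pi_\T y,D^2\Pi_\T z)-(D^2\Pi_\T(y-v),D^2\Pi_\T(z-w)).
\]
The second product obeys the same bound, thanks to \eqref{eq:Pi} and \eqref{eq:beta1}. For the first, the orthogonality of the $W_K$ gives
\[
(D^2\Pi_\T y,D^2\Pi_\T z)=\sum_{K\in\T_0}(D^2\Pi_Ky,D^2\Pi_Kz)_K+\sum_{K\in\K\setminus\D(\T)}(W_Ky,W_Kz).
\]
By \eqref{eq:Pi}, we have $\|D^2\Pi_Ky\|_K\lesssim\beta(y,K)$ for $K\in\T_0$. Since $W_K$ vanishes on $\pol_2$, the same estimate on $K$ and its children gives $\|W_Ky\|\lesssim\beta(y,K)$ for all $K\in\K$. This proves the second claim.
\end{proof}

\begin{lem}[Off-diagonal decay]\label{lem:decay}
Let $y,z\in H^2_0(\Omega)$ be decomposed as in Lemma~\ref{lem:atoms}, and let $L\ge0$. If $\M\subset\T$ and $\A,\A'\subset\Q$ satisfy $\dist(\M,\A)\ge L$ and $\dist(\A,\A')\ge L$, then, respectively,
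\begin{align}
\xi(\I y_\A,\M)&\lesssim2^{-L/2}c_y(\A),\label{eq:decay1}\\
|\B(\I y_\A,\I z_{\A'})|&\lesssim2^{-L/4}c_y(\A)\,c_z(\A').\label{eq:decay2}
\end{align}
\end{lem}

\begin{proof}
\step1 We first show that
\begin{equation}\label{eq:decay}
\beta(y_\A,\M)\lesssim2^{-L/2}c_y(\A)\qquad\text{for all }\M\subset\K\text{ with }\dist(\M,\A)\ge L .
\end{equation}
The boundedly many elements of $U_{L_0}(K)$ have size $\eqsim h_K$ and lie in a ball $B_K$ with centre $x_K$ and radius $\Lambda h_K$, for a fixed $\Lambda\eqsim1$. For $i\ge0$, let $\K_i=\{K\in\K\colon t_{i+1}<h_K\le t_i\}$. The balls $B_K$, $K\in\K_i$, have bounded overlap. Let $\varphi\in C_0^\infty(\Omega)$ be extended by zero. Choosing $q=0$ and using \eqref{eq:gamma}, we get
\[
\beta(\varphi,\K_i)^2\lesssim t_i^{-4}\|\varphi\|^2+t_i^{-2}\|\nabla\varphi\|^2+t_i^{-1}\|\nabla\varphi\|\,\|D^2\varphi\| .
\]
If $\K_i\cap\T_0=\emptyset$, then \eqref{eq:gamma} and the Bramble--Hilbert lemma on the balls $B_K$ also give
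\[
\beta(\varphi,\K_i)^2\lesssim t_i^2\|D^3\varphi\|^2 .
\]
We take $\varphi=y_{\A_j}$. We use the first bound if $j\ge i$, and also if $\K_i\cap\T_0\ne\emptyset$, in which case $i\lesssim1$. Otherwise we use the second bound. In all cases, \eqref{eq:level} yields
\[
\beta(y_{\A_j},\K_i)\lesssim2^{-|i-j|/2}c_y(\A_j).
\]

Now let $K\in\M\cap\K_i$. If the support of $y_Q$, $Q\in\A_j$, meets $B_K$, then \eqref{eq:dist} shows $L\le\dist(K,Q)\le|i-j|+C$ with $C\eqsim1$. Consequently,
\[
\beta(y_\A,\M\cap\K_i)\lesssim\sum_{j\colon|i-j|\ge L-C}2^{-|i-j|/2}c_y(\A_j).
\]
Taking the $\ell^2$-norm in $i$ and using Young's convolution inequality proves \eqref{eq:decay}.

\step2 Estimate \eqref{eq:decay1} follows from \eqref{eq:decay} and Lemma~\ref{lem:beta}. For \eqref{eq:decay2}, note that each $K\in\K$ has distance at least $L/2$ from $\A$ or from $\A'$. We split the sum in Lemma~\ref{lem:beta} accordingly. In each part we use the Cauchy--Schwarz inequality and apply \eqref{eq:decay}, with $L/2$ for one factor and with $0$ for the other.
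\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}\label{sec:loc}
Let $\T$ be stable, $\emptyset\ne\M\subset\T$ and $n\in\N$. The hidden constants below do not depend on $n$. As in Lemma~\ref{lem:data}, let $p=u_\T-\I u$. By that lemma and \eqref{eq:xi},
\begin{equation}\label{eq:start}
\eta_\T(\M)\le\eta(\I u,\M)+\xi(p,\M)\lesssim\mu(\T\cap U_{L_0}(\M))+\xi(p,\M).
\end{equation}
To bound $\xi(p,\M)$, we cut $p$ along a layer around $\M$ in which it is small.

\step1 We decompose $y=\E p$ as in Lemma~\ref{lem:atoms}. Then $p=\I y$ and $c_y(\Q)\lesssim\en p\lesssim\err(\T)$. For $Q\in\Q$, write $\rho(Q)=\dist(Q,\M)$. The $n$ layers $\{2jn\le\rho<2(j+1)n\}$, $j=1,\dots,n$, are disjoint. Hence there is a number $\ell$ with $2n\le\ell\le2n^2$ and
\[
c_y(\{\ell\le\rho<\ell+2n\})\le n^{-1/2}c_y(\Q)\lesssim n^{-1/2}\err(\T).
\]
We split $p=p_{\rm in}+p_{\rm mid}+p_{\rm out}$, where
\[
p_{\rm in}=\I y_{\{\rho<\ell\}},\qquad p_{\rm mid}=\I y_{\{\ell\le\rho<\ell+2n\}},\qquad p_{\rm out}=\I y_{\{\rho\ge\ell+2n\}} .
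\]
Lemmas~\ref{lem:I} and~\ref{lem:atoms} give $\en{p_{\rm mid}}\lesssim n^{-1/2}\err(\T)$. From \eqref{eq:xi} and \eqref{eq:decay1}, we obtain
\begin{equation}\label{eq:split}
\xi(p,\M)\lesssim\en{p_{\rm in}}+2^{-n}\err(\T).
\end{equation}

\step2 By \eqref{eq:infsup}, there is $w\in\V(\T)$ with $\en w\le1$ and $\alpha\en{p_{\rm in}}\le\B(p_{\rm in},w)$. We decompose $z=\E w$ as in Lemma~\ref{lem:atoms}, so that $c_z(\Q)\lesssim1$, and split $w=w_{\rm in}+w_{\rm out}$ with
\[
w_{\rm in}=\I z_{\{\rho<\ell+n\}},\qquad w_{\rm out}=\I z_{\{\rho\ge\ell+n\}} .
\]
Then $\en{w_{\rm in}}\lesssim1$ and
\[
\B(p_{\rm in},w)=\B(p_{\rm in},w_{\rm out})-\B(p_{\rm out},w_{\rm in})-\B(p_{\rm mid},w_{\rm in})+\B(p,w_{\rm in}).
\]
In each of the first two terms, the index sets have distance at least $n$. By \eqref{eq:decay2}, these terms are $\lesssim2^{-n/4}\err(\T)$ in modulus. The third term is $\lesssim n^{-1/2}\err(\T)$ by continuity of $\B$.

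For the last term we use \eqref{eq:data}. Let $\T'=\{K\in\T\colon\dist(K,\M)\ge\ell+2n\}$. Then $\xi(w_{\rm in},\T')\lesssim2^{-n/2}$ by \eqref{eq:decay1}, while $\xi(w_{\rm in},\T)\lesssim1$. For $K\in\T\setminus\T'$, we have $N^3(K)\subset U_{L_1}(\M)$ with $L_1=2n^2+2n+L_0$. Hence
\[
|\B(p,w_{\rm in})|\lesssim2^{-n/2}\err(\T)+\mu(\T\cap U_{L_1}(\M)).
\]
Combining these bounds with \eqref{eq:start} and \eqref{eq:split}, we find $C_2\eqsim1$ such that
\begin{equation}\label{eq:almost}
\eta_\T(\M)\le C_2n^{-1/2}\err(\T)+C_2\,\mu(\T\cap U_{L_1}(\M)).
\end{equation}

\step3 Given $\eps>0$, we fix $n$ with $C_2n^{-1/2}\le\eps/2$ and apply Lemma~\ref{lem:ehrling} with $\eps/(2C_2)$ in place of $\eps$. Together with \eqref{eq:e}, it provides $m$ and $C_\eps$ with
\[
C_2\,\mu(K)\le\frac\eps2\err(K)+C_\eps\,e(\D_m(K))\qquad\text{for all }K\in\T,
\]
where $\D_m(K)$ consists of $K$ and its descendants of relative generation less than $m$. The sets $\D_m(K)$, $K\in\T$, are pairwise disjoint, and $\D_m(K)\subset\D(\T)\cap U_{mL_0}(K)$. We take the $\ell^2$-norm over $K\in\T\cap U_{L_1}(\M)$ and insert the result in \eqref{eq:almost}. This proves \eqref{eq:loc} with $L=L_1+mL_0$.\qed

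\end{document}
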